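\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\Av}{Av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Invariant measures of skew products over typical IETs]{Invariant measures and orbit closures of skew products over typical IETs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the locally finite invariant measures and the orbit closures of the maps
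\[T_f(x,t)=(T(x),t+f(x)),\qquad (x,t)\in[0,1)\times\R,\]
where $T$ is a typical interval exchange transformation of genus at least two and $f$ is a typical step function of mean zero. Up to vertical translation, finitely many orbits are discrete, and all the others are dense. The ergodic locally finite invariant measures are the Lebesgue measure and the counting measures on the discrete orbits. The proof rests on an equidistribution theorem for the visits of Birkhoff sums to a bounded window, valid for every starting point.
\end{abstract}
\maketitle

\section{Introduction}

\emph{Interval exchange transformations} (IETs) describe the returns of linear flows on surfaces to a transversal. A typical IET is minimal and uniquely ergodic \cite{Ma,Ve}, so all of its orbits behave alike. This article determines what becomes of these two properties in the simplest extensions of IETs with infinite measure.

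Let $T=(\pi,\lambda)$ be an IET of $[0,1)$ with irreducible permutation $\pi$ and length vector $\lambda$. Its intervals are indexed by an alphabet $\A$ of $d$ letters. We identify a vector of $\R^\A$ with the step function taking these values on the exchanged intervals. Every such function of mean zero has the form
\[f_{b,\lambda}=b-\langle b,\lambda\rangle\one,\qquad b\in\R^\A,\quad \one=(1,\dots,1).\]
The \emph{skew product} with base $T$ and cocycle $f$ is
\[T_f:[0,1)\times\R\to[0,1)\times\R,\qquad T_f(x,t)=(T(x),t+f(x)).\]
The \emph{Birkhoff sums} $S_nf$, $n\in\Z$, are defined by $T_f^n(x,t)=(T^nx,t+S_nf(x))$. A measure is \emph{locally finite} if it is finite on each set $[0,1)\times[-R,R]$. We write $\Leb$ for the Lebesgue measure on the strip.

Suppose that $\pi$ has genus at least two. Let $\theta\in(0,1)$ be the ratio of the second to the first Lyapunov exponent of the Kontsevich--Zorich cocycle. We say that a mean-zero function $f$ has \emph{maximal deviation} if
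\[\limsup_{n\to\infty}\frac{\log\|S_nf\|_\infty}{\log n}=\theta .\]
For a.e.\ $\lambda$, this holds for all mean-zero $f\in\R^\A$ outside a proper subspace \cite{Zo2,Fo,AV}.

\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
Let $\pi$ be irreducible of genus at least two and let $b\in\R^\A$. For a.e.\ $\lambda$ such that $f=f_{b,\lambda}$ has maximal deviation, there is a union $E\subseteq[0,1)$ of at most $2d$ orbits of $T=(\pi,\lambda)$ with the following properties.
\begin{enumerate}
\item If $x\in E$, then $S_nf(x)=\pm|n|^{\theta+o(1)}$ as $|n|\to\infty$, with the same sign in both time directions. In particular, the $T_f$-orbit of $(x,t)$ is closed and discrete.
\item If $x\notin E$, then the $T_f$-orbit of $(x,t)$ is dense for every $t$.
\item Every locally finite $T_f$-invariant measure which vanishes on $E\times\R$ is a multiple of $\Leb$.
\end{enumerate}
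Thus, up to scalars, the ergodic locally finite invariant measures of $T_f$ are $\Leb$ and the counting measures on the orbits in \textup{(1)}.
\end{theorem}

\begin{remark}
For a.e.\ $b$, the hypothesis of maximal deviation holds for a.e.\ $\lambda$. Orbits as in (1) were discovered by Marmi, Moussa and Yoccoz \cite[\S3]{MMY}, who used them to construct affine IETs with wandering intervals. The theorem says that they are the only obstruction to minimality and to uniqueness of the invariant measure.
\end{remark}

Chaika and Robertson \cite{CR} proved that $\Leb$ is ergodic for typical step functions over linearly recurrent IETs. Argentieri, Berk and Trujillo \cite{ABT} extended this to typical IETs. The examples of Fr\k{a}czek and Ulcigrai \cite{FU} show that some genericity is necessary. These results concern almost every orbit.

The problem of describing \emph{all} locally finite invariant measures goes back to Aaronson, Nakada, Sarig and Solomyak \cite{ANSS}, who solved it for certain step functions over rotations. See also \cite{Co}, and \cite{Sa} for horocycle flows. In higher genus, classifications were obtained by Hooper \cite{Hoo} for certain directions on surfaces with many affine symmetries, and by Tumarkin \cite{Tu} for skew products of periodic type. The self-similar case is studied further in \cite{ACRT}. To our knowledge, no classification was known for a set of IETs of positive measure in any genus $g\geq2$.

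The usual answer in these works is a continuum of ergodic \emph{Maharam measures} $e^{-st}\,d\mu_s(x)\,dt$, with $\mu_s$ conformal. Theorem \ref{thm:main} shows that the typical picture in higher genus is different: for $s\ne0$, a Maharam measure is carried by $E\times\R$ and is not ergodic. The classification is closer to that of Dani \cite{Da} for horocycle flows on surfaces with cusps.

We deduce Theorem \ref{thm:main} from the following result. It says that every orbit segment which crosses a window by a wide margin is equidistributed in that window.

\begin{theorem}\label{thm:equi}
Let $\pi$ and $b$ be as above. For a.e.\ $\lambda$ such that $f=f_{b,\lambda}$ has maximal deviation, the following holds. Let $(x_k,t_k)\in[0,1)\times\R$ and $N_k\to\infty$ satisfy
\[\max_{0\le j<N_k}\big(t_k+S_jf(x_k)\big)=N_k^{\theta+o(1)},\qquad \min_{0\le j<N_k}\big(t_k+S_jf(x_k)\big)=-N_k^{\theta+o(1)}.\]
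Then there are numbers $V_k=N_k^{1-\theta+o(1)}$ such that
\[\frac1{V_k}\sum_{0\le j<N_k}\psi\big(T_f^j(x_k,t_k)\big)\longrightarrow\int\psi\,d\Leb\]
for every continuous compactly supported function $\psi$ on $[0,1]\times\R$.
\end{theorem}

Along the way we prove that the limit shapes of Birkhoff sums from \cite{MMY,Bu} have H\"older continuous occupation densities (Proposition \ref{prop:holder}). Both theorems apply to the step functions of \cite{CR,ABT}, with arbitrary prescribed jumps.

\begin{corollary}\label{cor:step}
Let $\pi$ be irreducible of genus at least two, let $m\ge1$, and let $s_1,\dots,s_m$ be non-zero real numbers. For a.e.\ $\lambda$ and a.e.\ $\beta\in(0,1)^m$, the conclusions of Theorems \ref{thm:main} and \ref{thm:equi} hold, with $d+m$ in place of $d$, for
\[f=\sum_{i=1}^m s_i\big(\one_{[0,\beta_i)}-\beta_i\big).\]
\end{corollary}

We do not treat genus one or cocycles with smaller deviation. Nor do we treat integer-valued cocycles, for which the mean-zero condition confines $\lambda$ to a hyperplane.

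\subsection{Scheme of the proof of Theorem \ref{thm:equi}}

An orbit segment of length $N$ meets about $N^\theta$ windows of unit height, and should visit each about $N^{1-\theta}$ times. We need to control every window. A second moment estimate and a union bound could achieve this only when $\theta<1/2$, so we use high moments.

The parameter over which we average is the \emph{tilt} $a=\langle b,\lambda\rangle$. Changing it adds a linear function of time to the Birkhoff sums. We move it by an amount which leaves the sums inside the Rokhlin towers of one level almost unchanged, but displaces these towers relative to one another. This resembles the nudging of \cite{CR,ABT}, and the same parameter is used in \cite{MMY} to separate maxima.

Averaging a high moment of an exponential sum over the tilt leaves only those tuples of towers whose starting times satisfy an approximate linear relation. We show that the towers meeting a given window satisfy few such relations. Iterating over the levels makes the moment too small to allow even one badly distributed window.

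It remains to bound the number of visits from below. For this we use the renormalization times at which $T$ is close to a periodic IET with a single cycle.

\subsection{Outline of the article}
Section \ref{sc:not} fixes the notation and contains two preliminary lemmas. In Section \ref{sc:main} we prove Theorem \ref{thm:main} and Corollary \ref{cor:step}, assuming Theorem \ref{thm:equi}. Section \ref{sc:equi} proves Theorem \ref{thm:equi}. The count of linear relations is carried out in Appendix \ref{app}.

\section{Notations}\label{sc:not}

\subsection{Rauzy--Veech induction}
For $v\in\R^\A$ and a word $w$, we write $v(w)$ for the sum of the entries of $v$ along $w$. We use the maximum norm $|v|$. For a non-negative matrix, $\|B\|$ is the largest row sum.

Fix a vertex $\pi_*$ of the Rauzy class, and a loop at $\pi_*$ which has a positive matrix and does not overlap itself. Stop the Rauzy--Veech induction each time it completes this loop. This defines a map of the simplex with countably many full projective branches and bounded distortion. It preserves a mixing probability measure equivalent to Lebesgue measure, and its cocycle is log-integrable; see \cite{Ve,Zo1} and \cite[\S4]{AGY}.

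Let $(\Omega,\mathbb P,\sigma)$ be the natural extension. A point $\omega$ consists of a \emph{past} and a length vector. By bounded distortion, $\mathbb P$ is equivalent to the product of the law of the past and Lebesgue measure.

For a given $\pi$, almost every $\lambda$ lies in one of countably many cones on which an initial Rauzy path from $\pi$ to $\pi_*$ is fixed. We work in one such cone. \emph{Level $0$} is the end of this path, which may be trivial if $\pi=\pi_*$. \emph{Level $n$} is reached after $n$ further stops. The length vectors having the same path up to level $n$ form a simplex, called a \emph{cylinder} of level $n$.

At level $n$, the interval $[0,1)$ is a union of $d$ Rokhlin towers. Their floors are intervals whose lengths tend to $0$ as $n\to\infty$. Let $W_n(\alpha)$ be the itinerary of the tower $\alpha$, and put $v^{(n)}_\alpha=v(W_n(\alpha))$. For $l\le n$, this tower is a stack of \emph{subtowers} of level $l$, listed by a word $W_{l,n}(\alpha)$. We identify a floor or a subtower with the prefix $w$ of $W_n(\alpha)$ lying below it. The matrix $B_{l,n}$ counts the letters of the words $W_{l,n}(\alpha)$, so $v^{(n)}=B_{l,n}v^{(l)}$. On $\Omega$, the objects $W_{l,n}$ and $B_{l,n}$ also make sense at negative levels.

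Since $B_{n,n+1}$ is positive, the words $W_{n,n+1}(\alpha)$ contain every letter and all begin with the same letter. Since every step ends with the fixed loop, there is $C_0$ such that
\begin{equation}\label{eq:bal}
\min_\alpha h^{(n)}_\alpha\ge|h^{(n)}|/C_0\qquad\text{for every positive vector $h$ and every $n\ge1$.}
\end{equation}

\subsection{Lyapunov exponents}
The two largest exponents $\theta_1>\theta_2$ are positive and simple \cite{Fo,AV}. Put $Q=e^{\theta_1}$. For a.e.\ $\omega$ there are Oseledets vectors $\hat h>0$ and $u$ such that
\[|\hat h^{(n)}|=Q^{n+o(|n|)},\qquad |u^{(n)}|=Q^{\theta n+o(|n|)},\qquad \|B_{l,n}\|=Q^{n-l+o(|l|+|n|)}\]
for $l\le n$ in $\Z$. The line of $\hat h$ and the plane spanned by $\hat h$ and $u$ depend only on the past. The vector $u$ has mean zero, and $\hat h^{(n)}$ satisfies \eqref{eq:bal} for all $n\in\Z$. Put
\[\rho_n=\sum_{k<n}\|B_{k,k+1}\|\,|u^{(k)}|=Q^{\theta n+o(|n|)}.\]

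Given a typical $T$, we attach a typical past to its IET of level $0$. There is $\theta'\in[0,\theta)$ such that every mean-zero $f$ satisfies $f^{(n)}=cu^{(n)}+O(Q^{\theta'n})$ for some $c$. Maximal deviation is equivalent to $c\neq0$. In that case we rescale $u$ so that $c=1$.

Split a proper prefix $w$ of $W_{l,n}(\alpha)$ into subtowers of decreasing levels. This gives
\begin{equation}\label{eq:pref}
|u^{(l)}(w)|\le\rho_n-\rho_l\qquad\text{and, for large $l$,}\qquad |f^{(l)}(w)|\le2(\rho_n-\rho_l).
\end{equation}
In the same way, $|f(w)|\le\frac32\rho_n$ for every floor $w$ of a tower of large level $n$. Also, on an orbit segment of length $N$ made of towers of level $0$, the sums of $f$ and $u$ differ by at most $N^{\theta'+o(1)}$.

Every orbit segment of length $N$ lies in two consecutive towers of some level $\log_QN+o(\log N)$. It also contains all the towers of another level of that size. Hence
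\begin{equation}\label{eq:osc}
\text{the oscillation of $S_jf$ on every orbit segment of length $N$ is $N^{\theta+o(1)}$.}
\end{equation}
Throughout, terms $o(\cdot)$ may depend on $T$, $f$ and fixed parameters. They are uniform in points, towers and windows.

\subsection{Clusters}
Let $\M_{l,n}$ be the maximum, over $\alpha\in\A$ and $c\in\R$, of the number of proper prefixes $w$ of $W_{l,n}(\alpha)$ with $|u^{(l)}(w)-c|\le3\rho_l$. This is a stationary family, and $\M_{l,n}\le\|B_{l,n}\|$. By \eqref{eq:pref}, $\M_{l,n}\le\M_{l,k}\M_{k,n}$. Kingman's theorem gives a constant $\gamma$ such that
\[\tfrac1n\log_Q\M_{0,n}\to\gamma\qquad\text{almost surely and in }L^1.\]
By the pigeonhole principle, $\gamma\ge1-\theta>0$. Equality will be proved in Lemma \ref{lem:gamma}.

Let $f$ have maximal deviation. The \emph{cluster} $A_{l,n}(\alpha,c)$ is the set of subtowers $w$ of level $l$, in the tower $\alpha$ of level $n$, such that $|f(w)-c|\le2\rho_l$.

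\begin{lemma}\label{lem:cluster}
The following statements hold for a.e.\ $T$.
\begin{enumerate}
\item Fix $L$, let $l$ be large, and let $l\le k<k'\le\min\{k+L,n\}$. In each subtower of level $k'$, at most $\M_{k,k'}$ subtowers of level $k$ contain an element of $A_{l,n}(\alpha,c)$.
\item For $0\le l\le n$, we have $\#A_{l,n}(\alpha,c)\le Q^{\gamma(n-l)+o(n)}$.
\item For $0\le l\le n$, a tower of level $n$ has at most $Q^{l+\gamma(n-l)+o(n)}$ floors $w$ with $|f(w)-c|\le Q^{\theta l}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subtower $w$ as in (1) satisfies $|f(w)-c|\le2\rho_k$, by \eqref{eq:pref}. Inside a tower of level $k'$, the partial sums of $f^{(k)}$ and $u^{(k)}$ differ by at most $Q^{\theta'k+o(k)}\le\rho_k$. This proves (1).

For (2), cut $[l,n]$ at the multiples of $L$ and apply (1) to the complete blocks. The incomplete blocks and the finitely many small levels cost a factor $Q^{o(n)}$. Birkhoff's theorem for $\sigma^L$ gives (2) with $\E\log_Q\M_{0,L}/L$ in place of $\gamma$. Now let $L\to\infty$.

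The floors in (3) lie in $Q^{o(n)}$ clusters, and a tower of level $l$ has $Q^{l+o(n)}$ floors.
\end{proof}

\subsection{Tilting}\label{sc:tilt}
Fix $b\in\R^\A$ and a positive vector $h$. Normalize length vectors by $\langle h,\lambda\rangle=1$, which does not change the measure class. Put
\[f_a=b-ah,\qquad a(\lambda)=\langle b,\lambda\rangle,\qquad f=f_{a(\lambda)},\qquad q_n=|h^{(n)}|.\]
We use two cases.
\begin{itemize}
\item In the main theorems, $h=\one$.
\item In the \emph{stationary case}, $T$ is the IET of level $0$, $h=\hat h$, and $b$ is chosen from the past so that $b,\hat h$ span the plane of $u,\hat h$. Then $f$ is a non-zero multiple of $u$.
\end{itemize}
By Fubini's theorem, a Borel statement valid for every $(b,h)$ and a.e.\ $\lambda$ holds for $\mathbb P$-a.e.\ $\omega$ in the stationary case.

Write $\Av_r\Phi(a)$ for the mean of $\Phi$ over $[a-r,a+r]$.

\begin{lemma}\label{lem:tilt}
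Let $\Delta$ be a cylinder of level $n$, with normalized Lebesgue measure. Let $J_\Delta$ be the range of $a(\cdot)$ on $\Delta$, assumed non-degenerate.
\begin{enumerate}
\item For every $\lambda\in\Delta$ we have $|J_\Delta|\ge|f^{(n)}|/q_n$. The law of $a(\lambda)$ has density at most $d/|J_\Delta|$.
\item Let $\Phi\ge0$ be continuous, let $r\le|J_\Delta|$ and let $K>0$. The probability that
\[\sup_{r'\le r}\Av_{r'}\Phi(a(\lambda))>K\Av_{2r}\Phi(a(\lambda))\]
is at most $C/K$, where $C$ depends only on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the vertices of $\Delta$, the function $a$ takes the values $b^{(n)}_\alpha/h^{(n)}_\alpha=a(\lambda)+f^{(n)}_\alpha/h^{(n)}_\alpha$. This gives the lower bound on $|J_\Delta|$. The simplex contains the two cones over any level set of $a$ whose apexes are the vertices where $a$ is extremal. Comparing volumes gives the bound on the density.

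For (2), cover $J_\Delta$ by at most $2|J_\Delta|/r$ intervals $I$ of length $r$. For $a\in I$ we have $[a-r,a+r]\subseteq3I\subseteq[a-2r,a+2r]$. By the maximal inequality for $\Phi\one_{3I}$, the displayed inequality holds on a subset of $I$ of measure $O(r/K)$. Now use (1).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sc:main}

In this section $h=\one$, and we assume Theorem \ref{thm:equi}. Steps 1 and 2 are a variant of the argument of \cite[\S3]{MMY}.

\subsection*{Step 1 - Distant maxima have different heights}
Fix a rational $\epsilon\in(0,\theta)$. For each $n$, put
\[l=\lfloor(1-\epsilon/10)n\rfloor,\qquad Y=Q^{(\theta-\epsilon/2)n}.\]
Let $\mathcal W_n$ be the set of factors of the words $W_n(\alpha)W_n(\beta)$ which consist of complete subtowers of level $l$. It has at most $Q^{2(n-l)+o(n)}$ elements.

For $w\in\mathcal W_n$, let $\Theta(a)$ be the maximum of $f_a$ over the prefixes of $w$. We say that $w$ has a \emph{tie} at $a$ if two prefixes, whose lengths differ by at least $q_l$, both satisfy $f_a\ge\Theta(a)-Y$.

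The function $\Theta$ is convex, and $\Theta''$ is a measure of mass at most $2q_n$. If there is a tie at $a$ and $r=4Y/q_l$, then
\[\Theta(a+r)+\Theta(a-r)-2\Theta(a)\ge rq_l-2Y=rq_l/2 .\]
Thus $\Theta''([a-r,a+r])\ge q_l/2$. By Fubini's theorem, the ties form a set of measure at most $32Yq_n/q_l^2$.

Consider a cylinder of level $n$ containing a typical $\lambda$ for which $f$ has maximal deviation. By Lemma \ref{lem:tilt}(1), the conditional probability that some $w\in\mathcal W_n$ has a tie is at most
\[Q^{4(n-l)-\epsilon n/2+o(n)}\le Q^{-\epsilon n/20}\]
for large $n$. Apply the Borel--Cantelli lemma to the cylinders satisfying this last bound. For a.e.\ such $\lambda$ and all large $n$, no word of $\mathcal W_n$ has a tie at $a(\lambda)$. The same holds for $-f$.

\subsection*{Step 2 - The exceptional orbits}
Put $M^\pm_x(N)=\max_{|j|\le N}\pm S_jf(x)$. Let $E^\pm$ be the set of points $x$ such that, for some $\epsilon>0$, we have $M_x^\pm(N)\le N^{\theta-\epsilon}$ for all large $N$. These sets are invariant. Put $E=E^+\cup E^-$.

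Let $x\in E^+$, with $\epsilon\in(0,\theta)$ rational. Suppose that $S_jf(x)\ge-|j|^{\theta-\epsilon}$ for some large $|j|$. The orbit segment between the times $0$ and $j$ lies in two consecutive towers of a level $n=\log_Q|j|+o(\log|j|)$, and $q_l\le|j|$. Completing the segment to subtowers of level $l$ gives a word of $\mathcal W_n$. On this word the sums are $O(|j|^{\theta-\epsilon})=o(Y)$ from above, so the times $0$ and $j$ form a tie. This contradicts Step 1.

Thus $S_jf(x)<-|j|^{\theta-\epsilon}$ for all large $|j|$. In particular the sums are bounded above, so the argument applies with every $\epsilon$. Together with \eqref{eq:osc}, this proves (1).

Each orbit in $E^+$ has a last point at which the Birkhoff sums attain their maximum. In any tower containing it, this point occupies the last floor $w$ at which $f(w)$ is maximal. So at each level all these points lie in $d$ floors, and there are at most $d$ of them. The set $E^-$ is treated in the same way.

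\subsection*{Step 3 - The other orbits}
Let $x\notin E$. By \eqref{eq:osc}, the larger of the numbers $M_x^\pm(N)$ is $N^{\theta+o(1)}$. Suppose that the smaller is at most $N^{\theta-\epsilon}$ for all large $N$. Both numbers have bounded increments in $N$, so the smaller one eventually has a fixed sign $\pm$. Then $x\in E$, a contradiction.

Hence there are $N_k\to\infty$ with $M_x^\pm(N_k)=N_k^{\theta+o(1)}$ for both signs. By Theorem \ref{thm:equi}, for every $t$,
\begin{equation}\label{eq:sub}
\frac1{V_k}\sum_{|j|\le N_k}\psi\big(T_f^j(x,t)\big)\to\int\psi\,d\Leb .
\end{equation}
This proves (2).

\subsection*{Step 4 - Invariant measures}
Let $\mu$ be as in (3), and put $K=[0,1)\times[-R,R]$. By Step 3, $\mu$-almost every orbit visits $K$ infinitely often. Since $\mu(K)<\infty$, the measure $\mu$ is conservative. So the first return map to $K$ is invertible and preserves $\mu|_K$.

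Let $\psi$ be continuous and supported in $[0,1]\times(-R,R)$. The forward and backward averages of $\psi$ under the return map converge $\mu$-a.e.\ to the same function. By \eqref{eq:sub}, this function is the constant $\frac1{2R}\int\psi\,d\Leb$. Integration gives
\[\int\psi\,d\mu=\frac{\mu(K)}{2R}\int\psi\,d\Leb .\]
As $R$ is arbitrary, (3) follows, and it implies that $\Leb$ is ergodic. Finally, finitely many vertical lines meet every orbit in $E\times\R$ exactly once. So an ergodic measure on $E\times\R$ is carried by one orbit. \qed

\begin{proof}[Proof of Corollary \ref{cor:step}]
Marking the points $\beta_i$ turns $T$ into an IET of $d+m$ intervals, with the same genus and the same $\theta$. There are finitely many orderings of the $\beta_i$ and the discontinuities of $T$. For each ordering, the new length vector $\lambda'$ is obtained from $(\lambda,\beta)$ by a linear change of coordinates, and $f=f_{b,\lambda'}$ for a fixed $b$. It therefore suffices to show that $f$ has maximal deviation for a.e.\ $(\lambda,\beta)$.

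We use the dual finitely additive measures of \cite{Bu}, for the unmarked IET. Let $z\mapsto z^{(n)}$ be the linear map which sends $\lambda$ to the length vector of level $n$ along the Rauzy path. The vectors with $|z^{(n)}|\le Q^{-\theta n+o(n)}$ form a plane containing $\lambda$. Choose $z\neq0$ in this plane with sum zero.

Give each floor of the tower $\alpha$ of level $n$ the weight $z^{(n)}_\alpha$. These weights are consistent. A subinterval of a floor of level $n$ is, up to its endpoints, a union of at most $Q^{o(k)}$ floors of each level $k\ge n$. So the weights extend to a finitely additive $T$-invariant function $\Xi$ of intervals, and $|\Xi|\le Q^{-\theta n+o(n)}$ on such subintervals. In particular, $G(\beta)=\Xi([0,\beta))$ is continuous.

On the base of a tower, the sum of $f$ along the tower is a step function with at most $m$ jumps. By invariance,
\[\Big|\sum_is_iG(\beta_i)\Big|=\Big|\int f\,d\Xi\Big|\le Q^{-\theta n+o(n)}\max_{j\le q_n}\|S_jf\|_\infty .\]
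Thus $f$ has maximal deviation whenever $\sum s_iG(\beta_i)\ne0$. By Fubini's theorem, it remains to show that the level sets of $G$ are null.

Consider the largest proportion of a floor of level $n$ on which $G$ can agree with an affine function. This number depends only on the renormalized IET. It is less than $1$: otherwise $G$ would be affine on a floor, by continuity, and $z^{(n+1)}$ would be proportional to the length vector. By recurrence, the proportion is bounded away from $1$ for infinitely many $n$. The martingale convergence theorem now excludes a level set of positive measure.
\end{proof}

\section{Proof of Theorem \ref{thm:equi}}\label{sc:equi}

We use the setting of Section \ref{sc:tilt}. The first ingredient says that the starting times $h(w)$ of the subtowers in a cluster satisfy few linear relations. It is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:add}
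For every $\epsilon>0$ there are integers $L,p\ge1$ with the following property, for a.e.\ $T$, every $f$ of maximal deviation and every positive $h$. Let $l<n$ be large multiples of $L$, let $A=A_{l,n}(\alpha,c)$ and let $y\in\R$. For every choice of signs, the number of tuples $(w_1,\dots,w_{2p-1})\in A^{2p-1}$ with
\[|\pm h(w_1)\pm\dots\pm h(w_{2p-1})-y|\le q_l\]
is at most $Q^{((2p-1)\gamma-1+\epsilon)(n-l)+o(n)}$.
\end{proposition}

\subsection{Cancellation in every window}
Let $\mathcal F(K)$ be the set of functions $\varphi$ supported in $[-K,K]$ with $\|\varphi\|_{C^3}\le K$ and $\int\varphi=0$. If $U$ is a floor of some fixed level, then $\sum_{w\subseteq U}$ denotes a sum over those floors of a given higher tower which lie in $U$.

\begin{proposition}\label{prop:cancel}
There is $\delta\in(0,1)$, depending only on the Rauzy class, such that the following holds for every $(b,h)$ and a.e.\ $\lambda$ for which $f$ has maximal deviation. Fix a floor $U$ and $\kappa>0$. Let $n$ be large, let $0\le l\le(1-\kappa)n$, and let $\varphi\in\mathcal F(Q^{\delta(n-l)})$. Then, for every tower of level $n$ and every $c\in\R$,
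\[\Big|\sum_{w\subseteq U}\varphi\Big(\frac{f(w)-c}{Q^{\theta l}}\Big)\Big|\le Q^{l+(\gamma-\delta)(n-l)} .\]
\end{proposition}

This improves the bound of Lemma \ref{lem:cluster}(3) by a power.

\begin{proof}
Take $L$ and $p$ from Proposition \ref{prop:add} with $\epsilon=\gamma/2$. Choose $\delta$ such that
\begin{equation}\label{eq:delta}
\delta\,(12p+36+42p/\theta)<\gamma/2 .
\end{equation}
Specify $U$ by a level, a letter and a floor number. There are countably many such choices, and it suffices to treat rational $\kappa$.

Put $k=n-l$ and $D=Q^{\delta k}$. Since $k\ge\kappa n$, every factor $Q^{o(n)}$ is $D^{o(1)}$. Rescale by setting
\[\bar h=Q^{-l}h,\qquad \bar f_t=Q^{-\theta l}b-t\bar h,\qquad t_0=Q^{(1-\theta)l}a(\lambda),\]
so that $\bar f_{t_0}=Q^{-\theta l}f$. Choose multiples $n_0<\dots<n_m\le n$ of $L$, independently of $\lambda$, with
\[n_i=l+(20/\theta+i)\delta k+O(1),\qquad n-n_m\le\delta k+O(1).\]
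Put $K_i=Q^{n_i-l}$ and $r_i=D^9/K_i$. Then $K_{i+1}=K_iD^{1+o(1)}$. The towers of level $n_i$ have $\bar h$-height $K_iD^{o(1)}$, and
\[\bar\rho_i:=Q^{-\theta l}\rho_{n_i}=K_i^\theta D^{o(1)}\ge D^{20-o(1)}.\]

Fix a smooth function $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$. Let $\mathcal X=\{\xi:D^{-8}\le|\xi|\le D^8\}$. For the tower $\alpha$ of level $n_i$, define
\begin{align*}
G_{i,\alpha}(c,\xi,t)&=Q^{-l}\sum_{w\subseteq U}\chi\Big(\frac{\bar f_t(w)-c}{D^{10}}\Big)\,e^{2\pi\sqrt{-1}\,\xi(\bar f_t(w)-c)},\\
\Phi_i(t)&=\sum_\alpha\int_{\mathcal X}\int_\R|G_{i,\alpha}(c,\xi,t)|^{2p}\,dc\,d\xi .
\end{align*}
The function $\Phi_i$ depends on $\lambda$ only through its cylinder of level $n_i$.

\smallskip
\emph{Averaging over the tilt.} Let $\chi_i(t)=\chi((t-t_0)/r_i)$. We claim that
\begin{equation}\label{eq:step}
\int\Phi_{i+1}\chi_i\,dt\le D^{2p\gamma-\gamma/2+o(1)}\int\Phi_i\chi_i\,dt+r_i .
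\end{equation}
Fix $\alpha$, $c$ and $\xi\in\mathcal X$. We have $G_{i+1,\alpha}=\sum_vH_v$, where $v$ runs over the subtowers of level $n_i$ and
\[H_v=G_{i,\alpha_v}(c-\bar f_t(v),\xi,t).\]
Here $\alpha_v$ is the letter of $v$. If $H_v\chi_i$ does not vanish identically in $t$, then
\[|\bar f_{t_0}(v)-c|\le\tfrac32\bar\rho_i+2D^{10}+2r_iK_{i+1}D^{o(1)}\le2\bar\rho_i .\]
So only the subtowers in one cluster $A$ contribute.

Expand $|\sum_{v\in A}H_v|^{2p}$ as a sum over tuples $(v_1,\dots,v_{2p})$. Call a tuple \emph{resonant} if
\[\Big|\sum_{j\le p}h(v_j)-\sum_{j>p}h(v_j)\Big|\le(2p+1)q_{n_i}.\]
For a non-resonant tuple, expand further into floors. Each term is then an oscillatory integral in $t$. Its phase is linear, with slope at least $K_iD^{-8-o(1)}$. Its amplitude is supported in an interval of length $4r_i$, and has $j$-th derivative $O_j\big((K_iD^{-9+o(1)})^j\big)$. Integration by parts bounds the term by $O_j(r_iD^{-j/2})$ for every $j$. The number of terms, and the ranges of $c$ and $\xi$, are bounded by a fixed power of $D$. Hence the non-resonant tuples contribute at most $r_i$ in total.

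For resonant tuples we use $\prod_j|H_{v_j}|\le\frac1{2p}\sum_j|H_{v_j}|^{2p}$. By Proposition \ref{prop:add}, at most
\[\Lambda=D^{(2p-1)\gamma-1+\gamma/2+o(1)}\]
resonant tuples have a prescribed subtower in a prescribed position. So their contribution is at most $\Lambda\sum_v\int|H_v|^{2p}\chi_i\,dt$.

Extend this sum to all the $D^{1+o(1)}$ subtowers, and integrate in $c$ and $\xi$. By translation invariance in $c$, each subtower contributes at most $\Lambda\int\Phi_i\chi_i\,dt$. This proves \eqref{eq:step}.

\smallskip
\emph{Iteration.} By Lemma \ref{lem:tilt}(1), the range of $t_0$ on the cylinder of level $n_{i+1}$ has length at least $K_{i+1}^{\theta-1}D^{-o(1)}\ge r_i$. For each $n$ there are $O(n)$ pairs $(l,i)$. Apply Lemma \ref{lem:tilt}(2), with $K=n^3$, to every cylinder whose range has length at least $r_i$. By the Borel--Cantelli lemma, for a.e.\ $\lambda$, all large $n$, and all $l$ and $i$,
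\[\sup_{r\le r_i/2}\Av_r\Phi_{i+1}(t_0)\le n^3\Av_{r_i}\Phi_{i+1}(t_0).\]
Put $\Psi_i=\sup_{r\le2r_i}\Av_r\Phi_i(t_0)$. Since $2r_{i+1}\le r_i/2$, inequality \eqref{eq:step} gives
\[\Psi_{i+1}\le D^{2p\gamma-\gamma/2+o(1)}(\Psi_i+1).\]
For $|t-t_0|\le2r_0$, the function $G_{0,\alpha}$ is bounded by $D^{21/\theta}$, and its support in $c$ has length at most $D^{21}$. Thus $\Psi_0\le D^{42p/\theta+30}$. The number of steps is bounded independently of $n$, so
\begin{equation}\label{eq:moment}
\Phi_m(t_0)\le\Psi_m\le D^{42p/\theta+31}\,Q^{(2p\gamma-\gamma/2)k}.
\end{equation}

\smallskip
\emph{From the moment to the maximum.} For the tower $\alpha$ of level $n_m$, put
\[Z(c)=Q^{-l}\sum_{w\subseteq U}\varphi(\bar f_{t_0}(w)-c)=\int_\R\hat\varphi(\xi)\,G_{m,\alpha}(c,\xi,t_0)\,d\xi .\]
We have $|\hat\varphi(\xi)|\le CD^3\min\{|\xi|,|\xi|^{-3}\}$. By Lemma \ref{lem:cluster}(3),
\[|G_{m,\alpha}(c,\xi,t_0)|\le D^{10+o(1)}Q^{\gamma k},\qquad |Z'(c)|\le D^{2+o(1)}Q^{\gamma k}.\]
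In particular, the frequencies outside $\mathcal X$ contribute at most $D^{-3+o(1)}Q^{\gamma k}$ to $Z$.

Suppose that $|Z(c)|>D^{-5/2}Q^{\gamma k}$ for some $c$. Then the contribution of $\mathcal X$ exceeds $D^{-3}Q^{\gamma k}$ in modulus on an interval of length $D^{-5}$. H\"older's inequality gives
\[D^{-5-6p}Q^{2p\gamma k}\le CD^{6p}\,\Phi_m(t_0),\]
which contradicts \eqref{eq:moment} and \eqref{eq:delta}. So $|Z|\le D^{-5/2}Q^{\gamma k}$ everywhere. A tower of level $n$ consists of at most $D^{1+o(1)}$ towers of level $n_m$, and the proposition follows.
\end{proof}

Fix a smooth even function $\zeta\ge0$ of integral $1$, supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$. Put $\zeta_s=s^{-1}\zeta(\cdot/s)$.

\begin{lemma}\label{lem:gamma}
We have $\gamma=1-\theta$.
\end{lemma}

\begin{proof}
Work in the stationary case. Apply Proposition \ref{prop:cancel} with $l=0$ and $\varphi=\zeta-\zeta_D$, where $D=Q^{\delta n}$, and sum over the floors $U$ of level $0$. By the definition of $\gamma$, the maximum of $\sum_w\zeta(f(w)-c)$ over towers and over $c$ is $Q^{\gamma n+o(n)}$. We bound the sum of $\zeta_D$ by Lemma \ref{lem:cluster}(3), at the level $l'=\lceil\delta n/\theta\rceil$. This yields
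\[Q^{\gamma n-o(n)}\le Q^{(1-\theta)l'+\gamma(n-l')+o(n)}+d\,Q^{(\gamma-\delta)n}.\]
Hence $\gamma\le1-\theta$. The reverse inequality was noted in Section \ref{sc:not}.
\end{proof}

\subsection{Occupation densities of limit shapes}
Since $\rho_k\to0$ as $k\to-\infty$, for a.e.\ $\omega$ there are continuous functions $F_{n,\alpha}:[0,\hat h^{(n)}_\alpha]\to[-\rho_n,\rho_n]$ such that
\[F_{n,\alpha}\big(\hat h^{(k)}(w)\big)=u^{(k)}(w)\qquad\text{for all $k\le n$ and all prefixes $w$ of }W_{k,n}(\alpha).\]
These are the \emph{limit shapes} of \cite{MMY}; see also \cite{Bu}. The graph of $F_{n,\alpha}$ is the concatenation of the graphs of its subtowers.

The shape associated with $u-a\hat h$ is $F_{n,\alpha}(t)-at$. Let $\nu^a_{n,\alpha}$ be its \emph{occupation measure}, that is, the image of Lebesgue measure under this function. Up to scaling and a shift of $a$, this family depends only on the past.

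\begin{proposition}\label{prop:holder}
For a.e.\ $\omega$, the measures $\nu^a_{0,\alpha}$ have H\"older continuous densities for all $a\in\R$. The H\"older norms are bounded when $a$ is bounded.
\end{proposition}

\begin{proof}
Fix $a_0>0$, and let $m(s)$ be the supremum of $\|\zeta_s*\nu^a_{0,\alpha}\|_\infty$ over $\alpha$ and $|a|\le a_0$. Every interval $I$ with $|I|\ge s$ satisfies $\nu^a_{0,\alpha}(I)\le Cm(s)|I|$. Put $\varphi_s=\zeta_s-\zeta_{2s}$. We shall find $\eta>0$ such that, for small $s$,
\begin{equation}\label{eq:LP}
\|\varphi_s*\nu^a_{0,\alpha}\|_\infty\le s^\eta m(s).
\end{equation}
This implies $(1-s^\eta)m(s)\le m(2s)$, so $m$ is bounded along the dyadic scales. The functions $\zeta_s*\nu^a_{0,\alpha}$ are then $O(1/s)$-Lipschitz, and they converge uniformly at the rate $O(s^\eta)$. The proposition follows.

Let $\Omega_K$ be the set of $\omega$ for which the conclusion of Proposition \ref{prop:cancel} holds for $f=u/|u|$, for $l=0$, for all floors of level $0$, for all $n\ge K$ and for all $\varphi\in\mathcal F(Q^{\delta n/2})$. Choose $K$ with $\mathbb P(\Omega_K)>0$. By the ergodic theorem, for small $s$ there is $k$ with
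\[\sigma^{-k}\omega\in\Omega_K,\qquad s=Q^{-\theta k+o(k)}.\]
Put $n=\lfloor(1-\theta)k/2\rfloor$ and $j=n-k$. In this proof, $q_i=|\hat h^{(i)}|$.

The measure $\nu^0_{j,\beta}$ is a sum of translates of the measures $\nu^0_{-k,\beta'}$. The functions
\[y\mapsto\frac{|u^{(-k)}|}{q_{-k}}\,\big(\varphi_s*\nu^0_{-k,\beta'}\big)\big(-|u^{(-k)}|\,y\big)\]
belong to $\mathcal F(Q^{o(k)})$. The definition of $\Omega_K$ and Lemma \ref{lem:gamma} therefore give
\begin{equation}\label{eq:piece}
\|\varphi_s*\nu^0_{j,\beta}\|_\infty\le d\,\frac{q_{-k}}{|u^{(-k)}|}\,Q^{(1-\theta-\delta)n}=\frac{q_j}{\rho_j}\,Q^{-\delta n+o(k)}.
\end{equation}

Now cut the tower $\alpha$ of level $0$ into subtowers of level $j$. On each of them, the term $at$ varies by at most $a_0q_j=sQ^{-n+o(k)}$. Replacing it by a constant on each subtower changes $\varphi_s*\nu^a_{0,\alpha}(c)$ by at most
\[Cs^{-2}q_j\,\nu^a_{0,\alpha}([c-4s,c+4s])\le Q^{-n+o(k)}m(s).\]
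After this replacement, each subtower contributes at most the quantity in \eqref{eq:piece}. A subtower which contributes has its whole range within $3\rho_j$ of $c$, and has mass at least $q_j/C_0$. So there are at most $Cm(s)\rho_j/q_j$ such subtowers. Altogether,
\[|\varphi_s*\nu^a_{0,\alpha}(c)|\le Q^{-\delta n+o(k)}m(s),\]
which gives \eqref{eq:LP}.
\end{proof}

\subsection{A lower bound for the densities}
For a word $w$ in the letters of level $0$, let $F_w$ be the concatenation of the corresponding shapes. Let $\nu_w$ be its occupation measure.

\begin{proposition}\label{prop:lower}
There are $C_1>0$ and a set $\Omega_1\subseteq\Omega$ of positive probability with the following property. Let $\omega\in\Omega_1$, and normalize $|u|=|\hat h|=1$. If $w$ occurs in an itinerary of the IET of level $0$, then the density of $\nu_w$ is at least $1/C_1$ on
\[[\min F_w+C_1,\ \max F_w-C_1].\]
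\end{proposition}

\begin{proof}
Fix a past for which Proposition \ref{prop:holder} holds, and let $b$ be as in the stationary case. By Fubini's theorem, it suffices to find a non-empty open set of length vectors for which the conclusion holds with some constant.

\smallskip
\emph{A periodic IET.} Let $B$ be the matrix of a positive Rauzy path starting at $\pi_*$. Let $\lambda_0=B^{\mathsf T}e_\alpha$ be one of its rows, and let $q$ be the sum of its entries. For the lengths $B^{\mathsf T}(e_\alpha+\varepsilon\one)$, the tower $\alpha$ has $q$ floors of length $1+\varepsilon$, and the other towers have total measure $O(\varepsilon)$. Letting $\varepsilon\to0$, we see that $(\pi_*,\lambda_0)$ permutes the unit intervals of $[0,q)$ in a single cycle $\varpi$. Let $W$ be the itinerary of this cycle. Then $v(W)=\langle v,\lambda_0\rangle$ for every $v$.

Let $v_0$ be the vector of the form $b-a\hat h$ which is orthogonal to $\lambda_0$. It is non-zero, hence non-constant. Consider the vectors $\tau$ of sum zero whose proper partial sums are positive in the top order of $\pi_*$ and negative in the bottom order. They form a non-empty open subset of the hyperplane of sum zero. Choose one with $\langle v_0,\tau\rangle\ne0$.

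Put $\lambda=\lambda_0+\varepsilon\tau$. The estimates below hold as $\varepsilon\searrow0$, locally uniformly in $\tau$. They therefore yield an open set of length vectors.

\smallskip
\emph{Itineraries.} Cut each exchanged interval $I_\beta$ into $(\lambda_0)_\beta$ equal parts. The endpoints of the parts are $i+\varepsilon a_i$ before the exchange and $i+\varepsilon a_i'$ after it, for $0\le i\le q$. Here $a_i>0>a_i'$ for $0<i<q$, and both numbers vanish for $i=0,q$.

Consider a point at distance $y$ from the left end of part $i$, and let $j=\varpi(i)$. If $y\ge\varepsilon(a_j-a_j')$, its image lies in part $j$, at distance $y-\varepsilon(a_j-a_j')$ from the left end. Otherwise its image lies in part $j-1$, at distance $1+O(\varepsilon)$ from the left end.

Hence every itinerary is a concatenation of \emph{runs}. Each run is a factor of $\cdots WWW\cdots$ and contains $(1+o(1))/(\varepsilon H)$ periods, where $H=\sum_j(a_j-a_j')>0$.

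\smallskip
\emph{The density along a run.} Let $v=b-a\hat h$ be orthogonal to $\lambda$. It is a multiple of $u$, and we use it to define the shapes. We have $v\to v_0$, and
\[s:=v(W)=-\varepsilon\langle v,\tau\rangle .\]
So the total drift along a complete run tends to $r=-\langle v_0,\tau\rangle/H\neq0$.

Let $\mathcal I$ be the range of the shape of $W$ for the vector $v_0$, and let $\nu_*$ be its occupation measure. Every subinterval of $\mathcal I$ has positive $\nu_*$-measure. Let $y_i$ be the value of $F_w$ at the start of the first full period of the $i$-th complete run in $w$. Along this run, $F_w$ stays within $o(1)$ of the interval
\[\mathcal K_i=y_i+[0,r]+\mathcal I,\]
where $[0,r]$ is the segment with endpoints $0$ and $r$.

By Proposition \ref{prop:holder}, the occupation densities of $W$ for the vectors $v$ are equicontinuous. The full periods of the run contribute to the density at $c$ a Riemann sum of step $|s|$. Uniformly in $c$, this sum equals
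\begin{equation}\label{eq:riem}
|s|^{-1}\big(\nu_*(c-y_i-[0,r])+o(1)\big).
\end{equation}

\smallskip
\emph{Consecutive runs overlap.} The shapes of all letters begin with the shape of the same tower of level $-1$. For $v_0$ this common piece is not constant, since it contains every tower of level $-2$. Let $\mathcal I_0$ be its range.

Let $y$ be the value of $F_w$ at the junction of the runs $i$ and $i+1$. In the periodic continuation of either run, a letter starts at this junction. So $y+\mathcal I_0$ lies within $o(1)$ of both $\mathcal K_i$ and $\mathcal K_{i+1}$.

Put $\varsigma=\min\{|r|,|\mathcal I_0|/3\}$, and remove from each $\mathcal K_i$ its two end intervals of length $\varsigma$. Consecutive shortened intervals still intersect. If $c$ lies in the $i$-th of them, then $c-y_i-[0,r]$ meets $\mathcal I$ in an interval of length at least $\varsigma$. Thus \eqref{eq:riem} is at least $1$ for small $\varepsilon$.

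The two incomplete runs at the ends of $w$ have bounded oscillation. The shortened intervals therefore cover the range of $F_w$, except for a bounded margin at each end.
\end{proof}

\subsection{Conclusion of the proof}
Take $h=\one$. We drop the index $k$ and write $c=-t$. Choose $\kappa\in(0,\frac14)$ with $\theta(1-\kappa)^2>\theta'$, and put
\[\epsilon=\delta\kappa/4,\quad n=\lfloor(1-\epsilon)\log_QN\rfloor,\quad l=\lfloor(1-\kappa)n\rfloor,\quad s=Q^{\theta l},\]
\[V=\sum_{0\le j<N}\zeta_s(S_jf(x)-c).\]
By Lemmas \ref{lem:cluster}(3) and \ref{lem:gamma}, the orbit segment visits each window of unit height at most $N^{1-\theta+o(1)}$ times. In particular $V\le N^{1-\theta+o(1)}$. Call a quantity \emph{negligible} if it is $O(N^{1-\theta-\eta})$ for some $\eta>0$.

Let $U$ be a floor and let $\varphi\in C_c^\infty(\R)$. We claim that, up to a negligible error,
\begin{equation}\label{eq:llt}
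\sum_{0\le j<N}\one_U(T^jx)\,\varphi(S_jf(x)-c)=(|U|+o(1))\,V\int\varphi .
\end{equation}
Cut the segment into $N^{\epsilon+o(1)}$ complete towers of level $n$ and two incomplete ones. The incomplete ones contribute at most $Q^{(1-\theta)n+o(n)}$ to either side, which is negligible.

On the complete towers, apply Proposition \ref{prop:cancel} to $\varphi-(\int\varphi)\zeta$ and to the functions $\zeta_{Q^{\theta i}}-\zeta_{Q^{\theta(i+1)}}$ for $0\le i<l$. This replaces $\varphi$ by $(\int\varphi)\zeta_s$. The total error is at most
\[N^{\epsilon+o(1)}Q^{(1-\theta-\delta\kappa)n},\]
which is negligible.

Next cut these towers into subtowers of level $n'=\lfloor n/2\rfloor$. On each of them, $\zeta_s(S_jf(x)-c)$ varies by $O(\rho_{n'}/s^2)$. Replacing it by a constant costs at most $(\rho_{n'}/s)N^{1-\theta+o(1)}$ in total, which is negligible. By unique ergodicity, a proportion $|U|+o(1)$ of the floors of each subtower lies in $U$. This proves \eqref{eq:llt}.

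It remains to show that $V\ge N^{1-\theta-o(1)}$. Fix $\epsilon'\in(0,\frac14)$. By the ergodic theorem, there is a level
\[i=(1-\epsilon')\log_QN+o(\log N)\qquad\text{with}\qquad\sigma^i\omega\in\Omega_1 .\]
Let $F$ be the concatenation of the shapes of the complete towers of level $i$ in the segment. Translate it so that its initial value is the corresponding Birkhoff sum. Let $\nu$ be its occupation measure.

On each subtower of level $n'$, the values of $F$ and of $S_jf(x)$ differ by at most $O(\rho_{n'})+N^{\theta'+o(1)}=o(s)$. The number of floors of the subtower is comparable to its $\hat h$-height. Hence
\[V\ge C^{-1}s^{-1}\nu\big([c-s/4,\,c+s/4]\big).\]
By the hypothesis of the theorem, this interval lies inside the range of $F$, at distance $N^{\theta+o(1)}$ from both ends. That distance is much larger than $C_1|u^{(i)}|$. Proposition \ref{prop:lower} therefore gives
\[V\ge(C')^{-1}\,\frac{|\hat h^{(i)}|}{|u^{(i)}|}=N^{(1-\theta)(1-\epsilon')+o(1)}.\]
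As $\epsilon'$ is arbitrary, $V=N^{1-\theta+o(1)}$.

Dividing \eqref{eq:llt} by $V$ proves the theorem for $\psi(x,t)=\one_U(x)\varphi(t)$. The floors of level $n$ partition $[0,1)$ with mesh tending to $0$, so the general case follows by approximation. \qed

\appendix
\section{Proof of Proposition \ref{prop:add}}\label{app}

The proposition is a flattening statement, of the kind known for measures that do not concentrate at most scales \cite{RS,Sh,Kh}. We give a direct proof adapted to towers. It applies a central limit estimate at each scale, an idea we take from Hochman \cite{Hoc}. The counting in Step 1 is modelled on Pajor's proof of the Sauer--Shelah lemma.

Put $\kappa=\min\{\epsilon,1\}/7$, $\kappa_1=\gamma\kappa^2/8$ and $L'=\lfloor(1-\kappa)L\rfloor$. The $j$-th \emph{block} is the interval of levels $[jL,(j+1)L]$. Put
\[M_j=\M_{jL,(j+1)L},\qquad M_j'=\M_{jL,jL+L'}.\]
Call the block \emph{regular} if
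\[M_j\le Q^{(\gamma+\kappa_1)L},\qquad M_j'\le Q^{(\gamma+\kappa_1)L'},\qquad\|B_{jL,jL+L'}\|\ge C_0Q^{(1-2\kappa)L}.\]
By \eqref{eq:bal}, the last condition implies $q_{jL+L'}/q_{jL}\ge Q^{(1-2\kappa)L}$.

For large $L$, Kingman's theorem shows that a block is irregular with probability less than $\kappa$. It also shows that the integral of $\log_Q\|B_{0,L}\|$ over this event is less than $\kappa_1L$. There are $J=(n-l)/L$ blocks between $l$ and $n$. By Birkhoff's theorem, at most $\kappa J+o(n)$ of them are irregular, and the product of the norms of their matrices is at most $Q^{\kappa_1(n-l)+o(n)}$.

Below, constants $C$ depend only on $\kappa$ and $C_0$. We fix $L$ large in terms of these constants and of $\gamma$. Then we fix
\[r=2p-1\ge\max\{Q^{2L},\,4/(\gamma\kappa^2)\}.\]

\subsection*{Step 1 - Decompose the cluster into binary trees}
The subtowers of the levels $jL$ which contain an element of $A$ form a tree whose set of leaves is $A$. By Lemma \ref{lem:cluster}(1), a node of level $(j+1)L$ has at most $M_j$ children.

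Call two children \emph{separated} if their starting times $h(w)$ differ by at least $q_{jL+L'}/C_0$. A set of children with no separated pair lies in two subtowers of level $jL+L'$. It therefore has at most $2M_j'$ elements.

Let $S$ be a set of blocks. A non-empty set $P\subseteq A$ has \emph{type $S$} if, in the tree spanned by $P$, every node of level $(j+1)L$ has
\begin{itemize}
\item exactly two children, which are separated, when $j\in S$;
\item exactly one child when $j\notin S$.
\end{itemize}
We claim that every $A'\subseteq A$ satisfies
\begin{equation}\label{eq:pajor}
\#A'\le\sum_S\ \prod_{j\in S}M_j\prod_{j\notin S}2M_j',
\end{equation}
where $S$ runs over the types of the subsets of $A'$.

We argue by induction on the number of blocks. Let $j$ be the top block, and apply \eqref{eq:pajor} below each child of the root. For a type $S'$, consider the children below which $S'$ occurs. If two of them are separated, then $S'\cup\{j\}$ occurs in $A'$, and there are at most $M_j$ such children. Otherwise $S'$ occurs in $A'$, provided there is such a child, and there are at most $2M'_j$ of them. Summing over $S'$ proves the claim.

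Call a set \emph{rich} if it has a type which omits fewer than $\kappa J$ regular blocks. If $A'$ has no rich subset, then \eqref{eq:pajor} gives
\[\#A'\le4^JQ^{(\gamma+2\kappa_1-\gamma\kappa^2)(n-l)+o(n)}\le Q^{(\gamma-\gamma\kappa^2/2)(n-l)+o(n)}.\]
Remove rich subsets from $A$ one at a time. We obtain a partition of $A$ into rich sets and a remainder $A_0$ satisfying this bound.

By Lemma \ref{lem:cluster}(2), the number of $r$-tuples with at least half of their entries in $A_0$ is at most
\[Q^{(r\gamma-r\gamma\kappa^2/4)(n-l)+o(n)}\le Q^{(r\gamma-1)(n-l)+o(n)}.\]
For the other tuples, fix the entries lying in $A_0$ and the rich sets containing the remaining entries. Using Lemma \ref{lem:cluster}(2) again, it is enough to prove the following.

Let $r/2\le r'\le r$, and let $w_1,\dots,w_{r'}$ be independent, each uniformly distributed on a rich set. Then, for every $y$,
\begin{equation}\label{eq:anti}
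\operatorname{Prob}\Big(\Big|\sum_i\pm h(w_i)-y\Big|\le q_l\Big)\le Q^{-(1-7\kappa)(n-l)+o(n)}.
\end{equation}

\subsection*{Step 2 - Reveal the variables one block at a time}
Let $\E_j$ denote conditional expectation given the nodes of level $jL$ containing $w_1,\dots,w_{r'}$. Put
\[Y_j=\E_j\Big[\sum_i\pm h(w_i)\Big]-y,\qquad s_j=\sqrt r\,q_{jL}.\]
For large $L$ we have $s_{j+1}\ge2s_j$. Given the nodes of level $(j+1)L$,
\[\Delta_j:=Y_j-Y_{j+1}=\sum_i\varepsilon_i\delta_i,\]
where the $\varepsilon_i$ are independent fair signs and the $\delta_i\in[0,q_{(j+1)L}]$ are fixed numbers. If the block $j$ is regular and belongs to the type of the $i$-th set, then separation gives
\[2\delta_i\ge q_{jL+L'}/C_0-q_{jL}\ge q_{jL+L'}/(2C_0).\]

Hoeffding's bound gives $\E_{j+1}\exp\big(|\Delta_j|/(\kappa s_{j+1})\big)\le C$. We also have
\[\frac{|Y_j|}{s_j}\ge\frac{|Y_j|}{2s_j}+\frac{|Y_{j+1}|}{s_{j+1}}-\frac{|\Delta_j|}{s_{j+1}} .\]
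H\"older's inequality now yields
\begin{equation}\label{eq:super}
\E_{j+1}\,e^{-|Y_j|/s_j}\le C\,e^{-|Y_{j+1}|/s_{j+1}}\Big(\E_{j+1}\,e^{-|Y_j|/(2s_j)}\Big)^{1-\kappa}.
\end{equation}

Call a block \emph{good} if it is regular and belongs to the types of at least half of the $r'$ sets. Since the sets are rich, there are at least $(1-3\kappa)J-o(n)$ good blocks.

We use the Littlewood--Offord inequality of Erd\H{o}s \cite{Er}: if at least $r/4$ of the $\delta_i$ are at least $\delta_*$, then $\sum\varepsilon_i\delta_i$ lies in a given interval of length $\delta_*$ with probability $O(r^{-1/2})$. For a good block, it shows that $\Delta_j$ lies in a given interval of length $s_j$ with conditional probability at most
\[\frac C{\sqrt r}\Big(1+\frac{s_j}{q_{jL+L'}}\Big)\le CQ^{-(1-2\kappa)L}.\]
Summing over such intervals bounds the last expectation in \eqref{eq:super} by $CQ^{-(1-2\kappa)L}$. For the other blocks we bound it by $1$.

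Iterate \eqref{eq:super} over all the blocks. Since $C\le Q^{\kappa L}$ for large $L$, we obtain
\[\E\,e^{-|Y_{l/L}|/s_{l/L}}\le C^JQ^{-(1-\kappa)(1-2\kappa)(1-3\kappa)(n-l)+o(n)}\le Q^{-(1-7\kappa)(n-l)+o(n)}.\]
Finally, $Y_{l/L}=\sum_i\pm h(w_i)-y$ and $s_{l/L}\ge q_l$. Markov's inequality gives \eqref{eq:anti}, which completes the proof. \qed

\end{document}
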